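# Sharp asymptotics for the Dirac spectral flow and eta invariant without a contact hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any closed oriented Riemannian manifold of dimension $2m+1$, we show that the eta invariant of a Dirac operator coupled to a line bundle with curvature of size $r$ is $O(r^m)$. No contact, non-degeneracy or metric hypothesis is needed. This gives the optimal remainder in Taubes's spectral flow formula for every one-form. We also compute the coefficient of $r^m$, up to an explicit and sharp error carried by the closed magnetic field lines.

## 1. Introduction

Let $Y$ be a closed oriented Riemannian manifold of dimension $n=2m+1\ge3$. Let $S$ be a Dirac bundle of rank $2^mq$, for example a spin$^c$ spinor bundle, for which $q=1$. We use Hermitian Clifford multiplication, with $\sigma(\xi)^2=|\xi|^2$ and $\sigma(e^1)\cdots\sigma(e^n)=i^m$ in oriented orthonormal frames.

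Let $L$ be a Hermitian line bundle with a unitary connection, locally $d-i\alpha$, and curvature $F=d\alpha$. Put
$$D_L=-i\sum_j\sigma(e^j)\nabla_{e_j}\quad\text{on }S\otimes L .$$
The main example is $D_r=D-r\sigma(a)$, where $D$ is the Dirac operator of $S$ and $a$ is a real one-form. Here $F=r\,da$.

For an orthonormal eigenbasis $(\psi_j,\lambda_j)$ of $D_L$, define
$$\mu_x=\sum_j|\psi_j(x)|^2\delta_{\lambda_j},\qquad \theta_x(t)=\int\lambda e^{-t\lambda^2}d\mu_x,\qquad \eta(x)=\int_0^\infty\frac{\theta_x(t)}{\sqrt{\pi t}}\,dt .$$
Bismut and Freed [BF] proved that $\theta_x(t)=O(t^{1/2})$ for each fixed operator. The eta invariant is $\eta(D_L)=\int_Y\eta(x)\,dx$. By [APS], the spectral flow from $D$ to $D_r$ is an explicit polynomial in $r$ plus $\frac12(\eta(D_r)+\dim\ker D_r)$.

### Previous results

Taubes [Ta1, Ta2] found the leading term of the spectral flow. For a contact form on a three-manifold with an adapted metric, Tsai [Ts] bounded the remainder by $O(r^{3/2}(\log r)^{-1/2})$. He asked whether the next term has order $r$, and what its coefficient is. The best later results known to me are due to Savale.

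* For an arbitrary one-form and metric, $\eta(D_r)=o(r^{m+1/2})$ [S1].
* If $a$ is contact and the metric is *suitable*, then $\eta(D_r)=O(r^m)$, and there are $O(r^m)$ eigenvalues in a bounded interval [S2]. Suitable means that the ratios of the nonzero eigenvalues of $da$ are constant on $Y$. This is automatic in dimension three.
* If $a$ is contact, the eigenvalues of $da$ are constant, and the closed Reeb orbits have measure zero, then $r^{-m}\eta(D_r)$ converges to an explicit limit [S3, S4]. For such metrics [S4] also bounds the remainder by volumes of recurrence sets.

For regular magnetic fields on $\mathbb R^3$, Erdős and Solovej [ES] proved a bound on the density of zero modes that is linear in the field strength.

### New results

**Theorem 1.** There are $k$ and $C$, depending only on the Riemannian manifold $Y$ and on $S$, with the following property. For every $L$, every $x\in Y$ and every $\Lambda\ge1$, with $b=1+\|F\|_{C^k}$,
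$$|\eta(x)|\le Cb^m,\qquad \mu_x([-\Lambda,\Lambda])\le C\Lambda(b+\Lambda^2)^m .$$
In particular, $|\eta(D_L)|+\dim\ker D_L\le C(1+\|F\|_{C^k})^m$.

Now let $\omega$ be any closed two-form. Define the divergence-free vector field $X$ by $\iota_X\mathrm{vol}=\omega^m/m!$. On $U=\{X\ne0\}$ put $v=X/|X|$. Let $T(x)$ be the length of the orbit of $v$ through $x$ if that orbit is closed, and $T(x)=\infty$ otherwise.

At $x\in U$ choose an oriented orthonormal basis in which $\omega$ is a positive combination of the forms $e^{2j-1}\wedge e^{2j}$. Then $e_n=v$. Set
$$\mathcal E(x)=\frac{q\,|X|}{2(2\pi)^{m+1}}\sum_{j=1}^m dv^\flat(e_{2j-1},e_{2j}),$$
and set $\mathcal E=0$ outside $U$. This does not depend on the basis, because $\sum e^{2j-1}\wedge e^{2j}$ is the polar part of $\omega$. By (7.2) below, $\mathcal E$ is bounded.

**Theorem 2.** Let $L_r$ have curvature $r\omega$, where $r$ runs through an unbounded set of positive numbers. Then
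$$\limsup_{r\to\infty}\left(\Big|\frac{\eta(D_{L_r})}{r^m}-\int_Y\mathcal E\Big|+\frac{\dim\ker D_{L_r}}{r^m}\right)\le\frac q{(2\pi)^m}\int_U\frac{|X|}{T}.$$
In particular, if the closed orbits in $U$ have measure zero, then $r^{-m}\eta(D_{L_r})\to\int_Y\mathcal E$ and $\dim\ker D_{L_r}=o(r^m)$.

**Corollary 3.** Let $a$ be any smooth real one-form, and let the metric be arbitrary.

(a) The spectral flow from $D$ to $D_r$ is
$$-\frac{q\,r^{m+1}}{(2\pi)^{m+1}(m+1)!}\int_Ya\wedge(da)^m+O(r^m).$$

(b) Let $n=3$. In the conventions of [Ts], the spin$^c$ spectral flow from $A_0$ to $A_0-ira$ is
$$\mathsf f_a(A_0,r)=\frac{r^2}{32\pi^2}\int_Ya\wedge da+\frac r{32\pi^2}\int_Y\Big(2a\wedge iF_{A_0}-\frac{{*da}\wedge d{*da}}{|da|}\Big)+R(r),$$
where the quotient is taken to be zero where $da=0$, and
$$\limsup_{r\to\infty}\frac{|R(r)|}r\le\frac1{8\pi}\int_{\{da\neq0\}}\frac{|da|}T .$$

Theorem 1 improves the general bound $o(r^{m+1/2})$ to $O(r^m)$, pointwise and uniformly in the connection. Theorem 2 removes both the contact and the metric hypotheses from Savale's limit formula, and gives a sharp bound when the closed orbits have positive measure. The exponent $m$ and the constants in Theorem 2 and Corollary 3(b) are optimal (§8). We do not recover the rates of convergence that [S4] obtains for special flows.

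### Method

We compare $D_L$ near $x$ with an operator on $\mathbb R^n$, using a ball whose radius depends on how degenerate $F(x)$ is. Low-energy spinors travel along the field lines in one direction only. Consequently an imaginary gauge transformation along the field opens a spectral gap, while leaving the diagonal of the resolvent unchanged.

The conjugation is that of Combes and Thomas [CT]. Related complex deformations occur in the microhyperbolic method of Ivrii and Dimassi–Sjöstrand [DS, Ch. 12], which [S2] adapts using a Birkhoff normal form. We need no normal form, so the eigenvalues of $F$ may vary, cross and vanish.

## 2. A Euclidean model

### Conventions

Fix numbers $C_1,C_2,\dots$ and consider pairs $(L,b)$ with
$$b\ge1,\qquad \sup|F|\le b,\qquad\|F\|_{C^j}\le C_jb\quad(j\ge1).\tag{2.1}$$
We prove the estimates of Theorem 1 uniformly over such pairs and over $x$. This suffices. Indeed, if the theorem failed, for each $k$ some $L_k$ would violate it with $C=k$. The pairs $(L_k,1+\|F_k\|_{C^k})$ would then satisfy (2.1) for a suitable sequence $(C_j)$, a contradiction. Multiplying $b$ by a fixed constant, we may assume that $b$ is large.

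Write $h_\Lambda(\lambda)=h(\lambda/\Lambda)$, $\mu=\mu_x$ and $\mu(h)=\int h\,d\mu$. Set
$$p=m+3,\qquad f(\lambda)=\frac{\lambda}{(1+\lambda^2)^p},\qquad w(\lambda)=\frac1{(1+\lambda^2)^{p-1}},\qquad c_p=\int_0^\infty\frac{d\lambda}{(1+\lambda^2)^p}.$$
By the Laplace transform and Fubini's theorem,
$$\mu(f_\Lambda)=\frac1{(p-1)!\,\Lambda}\int_0^\infty u^{p-1}e^{-u}\theta_x(u/\Lambda^2)\,du,\qquad \eta(x)=\frac1{c_p}\int_0^\infty\mu(f_\Lambda)\frac{d\Lambda}\Lambda.\tag{2.2}$$
In particular $\mu(f_\Lambda)=O(\Lambda^{-2})$ for each fixed operator. We will also use
$$\int_0^{\Lambda_1}|f_\Lambda|\frac{d\Lambda}\Lambda\le Cw_{\Lambda_1}.\tag{2.3}$$

### The constant-field operator

Choose oriented normal coordinates $y$ at $x$ in which
$$F(x)=\sum_jB_j\,dy_{2j-1}\wedge dy_{2j},\qquad b\ge B_1\ge\dots\ge B_m\ge0 .$$
Trivialize $TY$, $S$ and $L$ by radial parallel transport. The matrices $\sigma_j=\sigma(e^j)$ are then constant, and $\alpha=\alpha_0+\alpha_1+O(b|y|^3)$, where
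$$\alpha_0=\tfrac12\sum_jB_j(y_{2j-1}dy_{2j}-y_{2j}dy_{2j-1}),\qquad\alpha_1=\tfrac13\sum_{k,a,c}(\nabla_kF)_{ac}(x)\,y_ky_a\,dy_c.\tag{2.4}$$
Put
$$\Pi_a=-i\partial_a-(\alpha_0)_a,\qquad \mathcal D_j=\sigma_{2j-1}\Pi_{2j-1}+\sigma_{2j}\Pi_{2j},\qquad\Sigma_j=-i\sigma_{2j-1}\sigma_{2j},$$
$$D_\perp=\sum_{j=1}^m\mathcal D_j,\qquad D_0=D_\perp+\sigma_n\Pi_n .$$
From now on $D_0$ denotes this operator on $\mathbb R^n$. The $\Sigma_j$ are commuting involutions with product $\sigma_n$, and
$$\mathcal D_j^2=\Pi_{2j-1}^2+\Pi_{2j}^2-B_j\Sigma_j,\qquad D_0^2=\sum_j\mathcal D_j^2+\Pi_n^2 .$$

Define the measure $\mu_0$ by $\mu_0(h)=\operatorname{tr}h(D_0)(0,0)$. It is even, because $y\mapsto-y$ anticommutes with $D_0$. If $B_m>0$, the kernel of $D_\perp$ is the lowest Landau level. It has density $q\prod(B_j/2\pi)$, and $D_\perp^2\ge2B_m$ on its complement. Hence
$$d\mu_0=q(2\pi)^{-m-1}B_1\cdots B_m\,d\lambda\qquad\text{on }|\lambda|<\sqrt{2B_m}.\tag{2.5}$$

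### The model operator

Conjugated by the square root of the volume density, $D_L$ takes the form
$$\tfrac12\sum_a\{\gamma^a,-i\partial_a-\alpha(\partial_a)\}+W.$$
Here $\gamma^a=\sigma_a+O(|y|^2)$ and $W=O(|y|)$ are Hermitian and independent of $L$.

Fix a cutoff $\chi$ equal to $1$ on the unit ball and supported in the ball of radius $2$. For small $\ell>0$ let $\chi_\ell=\chi(\cdot/\ell)$. Define $\tilde D$ on $\mathbb R^n$ by the same expression, with coefficients
$$\tilde\gamma^a=\sigma_a+c^a,\quad c^a=\chi_\ell(\gamma^a-\sigma_a),\quad\tilde\alpha=\alpha_0+\chi_\ell(\alpha-\alpha_0),\quad\tilde W=\chi_\ell W.$$
It is elliptic with bounded principal coefficients, so it is essentially self-adjoint on $C_c^\infty$. Let $\tilde\mu(h)=\operatorname{tr}h(\tilde D)(0,0)$. This is a positive measure, and $\tilde\mu(w)<\infty$ by local elliptic regularity.

Fix a real even Schwartz function $\rho$ with $\hat\rho\in C_c^\infty(-1,1)$ and $\hat\rho=1$ near $0$. Put $g=\operatorname{sign}-\operatorname{sign}*\rho$. Then $g$ is odd and $|g|\le Cw$.

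**Lemma 4.**

(a) For $\Lambda\ge1/\ell$ we have $\mu(w_\Lambda)\le C\tilde\mu(w_\Lambda)$, with $C$ depending only on $m$.

(b) For fixed data, $\tilde\mu(f_\Lambda)=O(\Lambda^{-2})$ as $\Lambda\to\infty$. With $\tilde\eta=c_p^{-1}\int_0^\infty\tilde\mu(f_\Lambda)\,d\Lambda/\Lambda$, we have
$$\eta(x)=\tilde\eta+(\mu-\tilde\mu)(g_{1/\ell}).\tag{2.6}$$

*Proof.* By finite propagation speed, $\mu(h)=\tilde\mu(h)$ whenever $\hat h\in C_c^\infty(-\ell,\ell)$. This extends to continuous $h=O(w)$ with Fourier support in $(-\ell,\ell)$, by mollifying $\hat h$ and using dominated convergence.

For (a), take a nonzero Schwartz function $\phi\ge0$ with Fourier support in $(-1,1)$. Then $w*\phi$ is bounded above and below by positive multiples of $w$. Apply the preceding identity to $(w*\phi)_\Lambda$.

For (b), let $d^\Lambda=f_\Lambda-f_\Lambda*\ell\rho(\ell\,\cdot)$. Then $(\mu-\tilde\mu)(f_\Lambda)=(\mu-\tilde\mu)(d^\Lambda)$. The Fourier transform of $d^\Lambda$ is $\Lambda\hat f(\Lambda t)(1-\hat\rho(\ell t))$, which is $O(\Lambda^{-\infty})$ in the Schwartz space. This gives the first claim. Now integrate against $c_p^{-1}d\Lambda/\Lambda$, using (2.3) for small $\Lambda$. Since $c_p^{-1}\int f_\Lambda\,d\Lambda/\Lambda=\operatorname{sign}$, we obtain (2.6). ∎

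**Lemma 5.** There is $C$, independent of small $\ell$, such that for $\psi\in C_c^\infty$,
$$B_m\langle(1-\sigma_n)\psi,\psi\rangle\le2\|\tilde D\psi\|^2+C(b\ell+\sqrt b)\|\psi\|^2 .$$

*Proof.* Write $\tilde D=\sum\sigma_a\tilde\Pi_a+\tilde W$, where
$$\tilde\Pi_a=-i(\tilde e_a+\tfrac12\operatorname{div}\tilde e_a)-\tilde\alpha(\tilde e_a),\qquad \tilde e_a=\partial_a+\chi_\ell(e_a-\partial_a).$$
The frame $\tilde e_a=\partial_a+O(\ell^2)$ is bounded in $C^2$, and $d\tilde\alpha=F(x)+O(b\ell)$. Therefore
$$[\tilde\Pi_a,\tilde\Pi_c]=iF_{ac}(x)+O(b\ell+1)+\sum_kO(1)\tilde\Pi_k .$$
Put $E=(b\ell+1)\|\psi\|^2+\|\tilde\Pi\psi\|\|\psi\|$. Expanding the square gives
$$\|\tilde D\psi\|^2=\|\tilde\Pi\psi\|^2-\sum_jB_j\langle\Sigma_j\psi,\psi\rangle+O(E).$$
In particular $\|\tilde\Pi\psi\|\le C(\|\tilde D\psi\|+\sqrt b\|\psi\|)$.

Expanding $\sum_j\|(\tilde\Pi_{2j-1}+i\tilde\Pi_{2j})\psi\|^2\ge0$ gives $\|\tilde\Pi\psi\|^2\ge\sum_jB_j\|\psi\|^2-CE$. Combine these estimates with $\sum_jB_j(1-\Sigma_j)\ge B_m(1-\sigma_n)$. ∎

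### The scales

Put
$$\tau=\max(B_m^{1/2},b^{1/3}),\qquad\ell_*=\epsilon\tau^2/b .$$
The small constant $\epsilon>0$ is fixed in Lemmas 6 and 10, and later constants may depend on it. Call $\ell$ *admissible* if
$$\epsilon b^{-1/3}\le\ell\le\epsilon(\tau^2/b)^{1/4}.$$
The radius $\ell_*$ is admissible. Every admissible radius satisfies
$$\ell\tau\ge\epsilon,\qquad\ell^2\sqrt b/\tau\le\epsilon^2.\tag{2.7}$$
All estimates in §§3–4 are uniform in admissible $\ell$.

## 3. Resolvent estimates

For $\Lambda>0$ put $\kappa_{2j-1}=\kappa_{2j}=(B_j+\Lambda^2)^{1/2}$ and $\kappa_n=\Lambda$. Define
$$Z_a=\frac{\Pi_a}{\kappa_a},\qquad Q=1+\sum_j\frac{\mathcal D_j^2}{\kappa_{2j}^2}+\frac{\Pi_n^2}{\Lambda^2},\qquad N(\Lambda)=\prod_a\kappa_a=\Lambda\prod_j(B_j+\Lambda^2).$$
The operator $Q$ commutes with $D_0$, and $1\le Q\le1+D_0^2/\Lambda^2$. Let $\|\psi\|_k=\|Q^{k/2}\psi\|$ for $k\in\mathbb Z$.

In the coordinates $\kappa_ay_a$, the $Z_a$ are the magnetic derivatives of a constant field whose components are at most $1$. Moreover $Q-\sum Z_a^2$ is a bounded constant matrix. So for $k\ge0$ the norm $\|\psi\|_k$ is uniformly equivalent to $\sum_{l\le k}\sum\|Z_{a_1}\cdots Z_{a_l}\psi\|$. The Sobolev inequality in these coordinates gives
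$$|\psi(0)|^2\le CN(\Lambda)\|\psi\|_{m+1}^2,\qquad\text{and hence}\qquad\mu_0(w_\Lambda)\le CN(\Lambda)\quad(\Lambda>0).\tag{3.1}$$

Put $\|\psi\|_{k,M}=\|\langle\Lambda y\rangle^M\psi\|_k$, where $\langle y\rangle=(1+|y|^2)^{1/2}$. For a family of operators $A$, write $A\in\mathcal O_d(c)$ if for each $k\in\mathbb Z$ there is $M_k$ such that
$$\|A\psi\|_{k,M}\le C_{k,M}\,c\,\|\psi\|_{k+d,M+M_k}\qquad\text{for all }M\in\mathbb R,$$
uniformly in the family. These classes have the following properties.

* They are preserved by adjoints. Under composition, orders add and sizes multiply.
* They do not change if $\Lambda$ is replaced by a comparable number.
* We have $Z_a\in\mathcal O_1(1)$. A matrix function $u$ with $|\partial^\nu u|\le C_\nu c\Lambda^{|\nu|}\langle\Lambda y\rangle^{M}$ for all $\nu$ lies in $\mathcal O_0(c)$.

By (3.1), $\|\delta_0\|^2_{-m-1,M}\le CN(\Lambda)$ for every $M$. Therefore
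$$A\in\mathcal O_{-2m-2}(c)\quad\Longrightarrow\quad|A(0,0)|\le CcN(\Lambda).\tag{3.2}$$

The perturbation is
$$V=\tilde D-D_0=\sum_ac^a\Pi_a+W'-\chi_\ell\sum_a\tilde\gamma^a(\alpha-\alpha_0)_a,\qquad W'=\tilde W-\tfrac i2\sum_a\partial_ac^a.\tag{3.3}$$
Fix $K\ge1$ and let $\Lambda\ge\tau/K$. By (2.7), $\chi_\ell\in\mathcal O_0(1)$. So $c^a\in\mathcal O_0(\Lambda^{-2})$, $W'\in\mathcal O_0(\Lambda^{-1})$, and the last term of (3.3) is in $\mathcal O_0(b\Lambda^{-2})$.

If also $\Lambda\le K\sqrt b$, then $\Pi_a\in\mathcal O_1(\sqrt b)$. Writing $V_1=-\sum\sigma_a(\alpha_1)_a$, we then get
$$V=\chi_\ell V_1+\mathcal O_1(b\Lambda^{-3}),\qquad V_1\in\mathcal O_0(b\Lambda^{-2}),\qquad V\in\mathcal O_1(b\Lambda^{-2}).\tag{3.4}$$
In this range $B_m\le K^2\Lambda^2$, so
$$N(\Lambda)\le C_Kb^{m-1}\Lambda^3.\tag{3.5}$$

**Lemma 6.** The following holds if $\epsilon$ is small enough, independently of $K$. Let $\Lambda\ge\tau/K$, and let $\zeta,s\in\mathbb C$ satisfy $|\zeta|,|s|\le K\Lambda$. Suppose that $P=\tilde D-\zeta-is\tilde\gamma^n$ is invertible on $L^2$ with $\|P^{-1}\|\le K/\Lambda$. Then $P^{-1}\in\mathcal O_{-1}(\Lambda^{-1})$, with constants depending on $K$. The same holds for $D_0-\zeta-is\sigma_n$.

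*Proof.* Replacing $\Lambda$ by $K\Lambda$, we may assume $\Lambda\ge\tau$. Let
$$P'=D_0+\sum_a c^a\Pi_a=D_0+\Lambda\sum_a u^aZ_a,\qquad u^a=\kappa_ac^a/\Lambda .$$
Since $\kappa_a/\Lambda\le\sqrt{2b}/\tau$, (2.7) gives $|u^a|\le C\epsilon^2$ with $C$ independent of $\epsilon$. It also gives $|\partial^\nu u^a|\le C_{\nu,\epsilon}\Lambda^{|\nu|}$.

We claim that for all $k\ge0$ and $\psi\in C_c^\infty$,
$$\|\psi\|_{k+1}\le C_k\big(\Lambda^{-1}\|P'\psi\|_k+\|\psi\|_k\big).$$
For $D_0$ in place of $P'$ this holds with constant $1$, because $Q\le1+D_0^2/\Lambda^2$ and the two operators commute. For $k=0,1$ we have
$$\Big\|\sum u^aZ_a\psi\Big\|_k\le C\epsilon^2\|\psi\|_{k+1}+C_\epsilon\|\psi\|_k,$$
and we choose $\epsilon$ so that the first term can be absorbed. For larger $k$, apply these two cases to $Q^j\psi$. The commutator $\Lambda^{-1}[P',Q^j]$ has degree at most $2j$ in the $Z_a$, with coefficients obeying the same derivative bounds as the $u^a$. This proves the claim.

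Since $b\Lambda^{-2}\le\Lambda$, the matrix function $P-P'$ satisfies $|\partial^\nu(P-P')|\le C_\nu\Lambda^{1+|\nu|}\langle\Lambda y\rangle^2$. Applying the claim to $\langle\Lambda y\rangle^M\psi$ gives
$$\|\psi\|_{k+1,M}\le C\big(\Lambda^{-1}\|P\psi\|_{k,M}+\|\psi\|_{k,M+2}\big).\tag{3.6}$$

Next let $\varphi$ be bounded and real, with $|\nabla\varphi|\le c\Lambda$ and $c$ small. Then $e^\varphi Pe^{-\varphi}=P+i\sum\tilde\gamma^a\partial_a\varphi$ has an inverse of norm $O(1/\Lambda)$. Take for $\varphi$ truncations of $M\log\langle c'\Lambda y\rangle$, with $c'$ small depending on $M$. We get
$$\|P^{-1}u\|_{0,M}\le C_M\Lambda^{-1}\|u\|_{0,M}\qquad(M\in\mathbb R).$$

For Schwartz $u$, the function $P^{-1}u$ is smooth by ellipticity. Apply (3.6) to $\chi(\cdot/R)P^{-1}u$, let $R\to\infty$, and induct on $k$. This gives the required bounds from index $k$ to index $k+1$ for $k\ge0$. The operator $P^*$ satisfies the same hypotheses, so duality gives them for $k<0$. The proof for $D_0$ is the case $V=0$. ∎

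Call $\Lambda(\tilde D\pm i\Lambda)^{-1}$ and $\Lambda(D_0\pm i\Lambda)^{-1}$ *normalized resolvents*. They lie in $\mathcal O_{-1}(1)$. The operator $w_\Lambda(\tilde D)$ is a product of $2p-2$ of them, and $f_\Lambda(\tilde D)$ is the average of two products of $2p-1$ of them. By (3.2),
$$\tilde\mu(w_\Lambda)\le CN(\Lambda)\qquad(\Lambda\ge\tau).\tag{3.7}$$

## 4. High and intermediate energies

**Lemma 7.** For $\Lambda\ge\sqrt b$ we have $|\tilde\mu(f_\Lambda)|\le Cb^{m+1}\Lambda^{-2}$.

*Proof.* Put $h=\sqrt b/\Lambda\le1$ and use the coordinates $\Lambda y$. Since $B_j\le\Lambda^2$, our weighted norms are equivalent to the ordinary weighted Sobolev norms, up to shifts of $M$. So the classes $\mathcal O_d$ no longer depend on $\Lambda$ or on the $B_j$.

Say that $A(h)$ *has an expansion of order $d$* if there are $A_j\in\mathcal O_d(1)$, independent of $h$, such that
$$A(h)=\sum_{j<J}h^jA_j+\mathcal O_d(h^J)\qquad\text{for every }J.$$
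The $A_j$ may depend on $L,b,x$, but all bounds must be uniform.

We have $\Lambda^{-1}=hb^{-1/2}$ and $(\ell\Lambda)^{-1}\le h/\epsilon$. The second relation shows that $1-\chi_\ell\in\mathcal O_0(h^J)$ for every $J$. Taylor's formula, (2.1) and (3.3) now show that $V$, $D_0/\Lambda$ and $\tilde D/\Lambda$ have expansions of order $1$. The last two have leading term $-i\sum\sigma_a\partial_a$. Iterating the resolvent identity, and bounding the remainder by Lemma 6, we see that the normalized resolvents have expansions of order $-1$.

By the resolvent identity, $\Lambda(f_\Lambda(\tilde D)-f_\Lambda(D_0))$ is a linear combination of products of one factor $V$ and $2p$ normalized resolvents. Since $\mu_0(f_\Lambda)=0$, taking diagonal values and undoing the dilation gives
$$\tilde\mu(f_\Lambda)=\Lambda^{n-1}\big(\mathsf P(h)+O(h^{n+1})\big).$$
Here $\mathsf P$ is a polynomial of degree at most $n$ with coefficients independent of $\Lambda$, and the remainder is uniform.

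Fix the data and let $\Lambda\to\infty$. By Lemma 4(b), $\mathsf P(h)=O(h^{n+1})$, so $\mathsf P=0$. Finally, $\Lambda^{n-1}h^{n+1}=b^{m+1}\Lambda^{-2}$. ∎

Let $I(\Lambda)$ be the term linear in $V_1$ in the formal resolvent expansion of $\operatorname{tr}f_\Lambda(D_0+V_1)(0,0)$.

**Lemma 8.** For $\tau/K\le\Lambda\le K\sqrt b$,
$$|\tilde\mu(f_\Lambda)-I(\Lambda)|\le C_Kb^m\big(b\Lambda^{-3}+\Lambda^{-1}\big).$$

*Proof.* Let $\beta=b\Lambda^{-3}\le K^3$. We have $1-\chi_\ell\in\mathcal O_0((\ell\Lambda)^{-3})\subset\mathcal O_0(\beta)$. So (3.4) gives
$$V/\Lambda\in\mathcal O_1(\beta),\qquad(V-V_1)/\Lambda\in\mathcal O_1(\beta^2+\beta/\Lambda).$$
Let $R$ and $R_0$ be the resolvents of $\tilde D$ and $D_0$ at $\pm i\Lambda$. From $R=R_0-R_0VR_0+RVR_0VR_0$ we get
$$\Lambda R=\Lambda R_0-\Lambda R_0V_1R_0+\mathcal O_{-1}(\beta^2+\beta/\Lambda).$$
Multiply these expansions, and use $\mu_0(f_\Lambda)=0$, (3.2) and (3.5). ∎

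The same argument gives $I(\Lambda)=O(b^m)$, but integrating that bound would lose a logarithm. We therefore compute $I$ exactly. Put
$$J_j=\sum_{a\in\{2j-1,2j\}}(\nabla_aF)_{na}(x),\qquad\mathsf k(s)=\frac1s-\frac s{\sinh^2s},\quad\mathsf k(0)=0 .$$
Then $\mathsf k\ge0$ on $[0,\infty)$, and $\int_0^\infty\mathsf k(s)\,ds/s=[\coth s-1/s]_0^\infty=1$.

**Lemma 9.** We have
$$I(\Lambda)=\frac1{(p-1)!\,\Lambda}\int_0^\infty u^{p-1}e^{-u}\vartheta(u/\Lambda^2)\,du,\qquad\vartheta(t)=\frac q{8\pi^{3/2}\sqrt t}\sum_jJ_j\,\mathsf k(tB_j)\prod_{i\ne j}\frac{B_i}{2\pi}.\tag{4.1}$$
Consequently $\int_0^\infty|I(\Lambda)|\,d\Lambda/\Lambda\le Cb^m$. If $B_m=0$, then $I=0$. If $B_m>0$, then
$$\frac1{c_p}\int_0^\infty I(\Lambda)\frac{d\Lambda}\Lambda=\frac q{8\pi^2}\sum_jJ_j\prod_{i\ne j}\frac{B_i}{2\pi}.\tag{4.2}$$

*Proof.* The consequences follow from (4.1) as in (2.2), so we prove (4.1).

*Step 1: symmetries.* Both $I$ and $J_j=\sum_a\partial_a(d\alpha_1)_{na}$ are linear in the quadratic one-form $\alpha_1$. Both are invariant under rotations of the planes $y^{(j)}=(y_{2j-1},y_{2j})$, since these rotations lift to symmetries of $D_0$. Both vanish if $\alpha_1=d\phi$. Indeed, the linear term of $f_\Lambda(D_0+V_1)$ is then $i[\phi,f_\Lambda(D_0)]$, whose diagonal is zero.

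We may therefore average $\alpha_1$ over these rotations. Modulo exact forms, the invariant quadratic one-forms are spanned by
$$y_n(y_{2j-1}dy_{2j}-y_{2j}dy_{2j-1})\qquad\text{and}\qquad-|y^{(j)}|^2dy_n .$$

For the first type, all $J_i$ vanish. Choose the standard representation in which the $\sigma_{2i}$ are imaginary and the other $\sigma_a$ are real. Complex conjugation, composed with the reflection of all the coordinates $y_{2i}$, anticommutes with $D_0$ and with $V_1$. Since $f$ is odd and $I$ is real, $I=0$.

For the second type, $J_i=4\delta_{ij}$ and $V_1=\sigma_n\varphi$, where $\varphi=|y^{(j)}|^2$. It remains to treat this case.

*Step 2: Duhamel's formula.* Let $H_t=e^{-tD_0^2}$ and $A=1+D_0^2/\Lambda^2$. The linear term of $f_\Lambda(D_0+V_1)$ is
$$\Lambda^{-1}V_1A^{-p}-\Lambda^{-3}D_0\sum_{k=1}^pA^{-k}\{D_0,V_1\}A^{k-p-1}.$$
The first summand vanishes at $(0,0)$. In the second, insert
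$$A^{-k}=\frac1{(k-1)!}\int_0^\infty u^{k-1}e^{-u}H_{u/\Lambda^2}\,du.$$
The resulting integrals of kernels converge locally uniformly, by Mehler's formula and $p>n/2+1$. The binomial theorem gives the first formula in (4.1), with
$$\vartheta(t)=-\int_0^t\operatorname{tr}\big[H_s(D_0^2V_1+D_0V_1D_0)H_{s'}\big](0,0)\,ds,\qquad s'=t-s .$$

Take the Fourier transform in $y_n$, with dual variable $\xi$. Up to terms odd in $\xi$,
$$D_0^2V_1+D_0V_1D_0=\sigma_n\big(2\xi^2\varphi+D_\perp[\mathcal D_j,\varphi]\big).$$
For $i\ne j$ the term $\mathcal D_i[\mathcal D_j,\varphi]$ anticommutes with $\Sigma_i$, so it contributes no trace. The remaining terms factor over the planes.

*Step 3: the planar computation.* On a plane with field $B$, write $\operatorname{str}=\operatorname{tr}(\Sigma\,\cdot)$ on $\mathbb C^2$. Mehler's formula for $\mathcal H_s=e^{-s\mathcal D^2}$ reads
$$\mathcal H_s(y,0)=h_s(y)e^{sB\Sigma},\qquad h_s(y)=\frac B{4\pi\sinh sB}e^{-\frac B4\coth(sB)|y|^2}.$$
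The case $B=0$ is understood as a limit. Each plane $i\ne j$ contributes the factor $\operatorname{str}\mathcal H_t(0,0)=B_i/2\pi$.

In the plane $j$, with $B=B_j$, differentiation gives
$$(\mathcal D\mathcal H_s)(y,0)=\frac{iB}{2\sinh sB}\,\sigma(y)h_s(y).$$
So $[\mathcal H_s\mathcal D\varphi\mathcal D\mathcal H_{s'}](0,0)$ is a scalar matrix, and its supertrace is zero. A Gaussian integral gives
$$\Psi(s,s'):=\operatorname{str}[\mathcal H_s\varphi\mathcal H_{s'}](0,0)=\frac2\pi\,\frac{\sinh sB\,\sinh s'B}{\sinh(s+s')B}.$$
Differentiating in the first variable,
$$\operatorname{str}[\mathcal H_s\mathcal D^2\varphi\mathcal H_{s'}](0,0)=-\partial_1\Psi=-\frac{2B}\pi\frac{\sinh^2s'B}{\sinh^2tB}.$$
Along $s+s'=t$ we have
$$\frac1t\int_0^t\Psi\,ds=\frac1\pi\Big(\coth tB-\frac1{tB}\Big),\qquad\int_0^t\partial_1\Psi\,ds=\frac1\pi\Big(\coth tB-\frac{tB}{\sinh^2tB}\Big).$$
Integration against $e^{-t\xi^2}d\xi/2\pi$ gives a factor $(4\pi t)^{-1/2}$ and replaces $2\xi^2$ by $1/t$. Hence
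$$\vartheta(t)=-\frac q{\sqrt{4\pi t}}\prod_{i\ne j}\frac{B_i}{2\pi}\int_0^t\Big(\frac\Psi t-\partial_1\Psi\Big)ds=\frac{q\,\mathsf k(tB_j)}{2\pi^{3/2}\sqrt t}\prod_{i\ne j}\frac{B_i}{2\pi}.$$
This is (4.1) with $J_i=4\delta_{ij}$. ∎

## 5. Low energies

**Lemma 10.** Suppose that $B_m\ge b^{2/3}$ and $\ell=\ell_*$. On $|\lambda|<\tau/8$ the measure $\tilde\mu$ is absolutely continuous, with density
$$q(2\pi)^{-m-1}B_1\cdots B_m+O(b^m/\tau).\tag{5.1}$$
Moreover,
$$|\tilde\mu(f_\Lambda)|\le Cb^m\Lambda/\tau\qquad(0<\Lambda\le\tau/12).\tag{5.2}$$

*Proof.* Here $\tau^2=B_m$, $b\ell=\epsilon\tau^2$ and $\sqrt b\le b^{-1/6}\tau^2$. For $\epsilon$ small and $b$ large we have $|c^n|\le1/8$, and Lemma 5 gives
$$\langle\tilde\gamma^n\psi,\psi\rangle\ge\tfrac34\|\psi\|^2-2\tau^{-2}\|\tilde D\psi\|^2.\tag{5.3}$$

*Step 1: opening a gap.* Put $\tilde D(s)=\tilde D-is\tilde\gamma^n$, which is formally $e^{-sy_n}\tilde De^{sy_n}$. Let $0\le s\le\tau/8$, $|\zeta|\le\tau/8$ and $\operatorname{Im}\zeta>0$.

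Suppose that $\|\psi\|=1$ and $\|(\tilde D(s)-\zeta)\psi\|\le\tau/8$. Then $\|\tilde D\psi\|\le\tau/2$, so $\langle\tilde\gamma^n\psi,\psi\rangle\ge1/4$ by (5.3). Hence the imaginary part of $\langle(\tilde D(s)-\zeta)\psi,\psi\rangle$ has absolute value at least $\operatorname{Im}\zeta+s/4$. It follows that for all $\psi$,
$$\|(\tilde D(s)-\zeta)\psi\|\ge\min\big(\tau/8,\ \operatorname{Im}\zeta+s/4\big)\|\psi\| .$$
The adjoint obeys the same bound. So $\tilde D(s)-\zeta$ is invertible. At $s=\tau/8$ its inverse has norm at most $32/\tau$, however small $\operatorname{Im}\zeta$ is. The operators $\tilde D(s)\pm i\tau$ have inverses of norm at most $2/\tau$, by a Neumann series.

*Step 2: the diagonal does not depend on $s$.* Consider
$$\Gamma(s)=\operatorname{tr}\big[(\tilde D(s)-\zeta)^{-1}\,w_\tau(\tilde D(s))\big](0,0),$$
where $w_\tau(\tilde D(s))$ is the corresponding product of resolvents. By Lemma 6 and the resolvent identity, $\Gamma$ is holomorphic on a connected complex neighbourhood of $[0,\tau/8]$. For imaginary $s$, conjugation by $e^{sy_n}$ is a unitary gauge transformation, which does not change diagonal values. Hence $\Gamma$ is constant.

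Both steps also apply to $D_0(s)=D_0-is\sigma_n$.

*Step 3: comparison.* Take $s=\tau/8$ and $\Lambda=\tau$. By (3.4),
$$\tilde D(s)-D_0(s)=V-isc^n\in\mathcal O_1(b\tau^{-2}).$$
By Step 1 and Lemma 6, all the resolvents involved lie in $\mathcal O_{-1}(1/\tau)$, uniformly in $\zeta$. The resolvent identity, (3.2) and (3.5) give
$$\Big|\int\frac{w_\tau(\lambda)}{\lambda-\zeta}\,d(\tilde\mu-\mu_0)(\lambda)\Big|\le C\frac b{\tau^4}N(\tau)\le C\frac{b^m}\tau.\tag{5.4}$$
By complex conjugation this holds for all non-real $\zeta$ with $|\zeta|\le\tau/8$. Stieltjes inversion and (2.5) give (5.1).

For (5.2), consider the rational function $\phi=f_\Lambda/w_\tau$. It vanishes at infinity and has poles only at $\pm i\Lambda$. So for real $\lambda$,
$$\phi(\lambda)=\frac1{2\pi i}\oint\frac{\phi(\zeta)}{\lambda-\zeta}\,d\zeta,$$
where the integral is over the two circles $|\zeta\mp i\Lambda|=\Lambda/2$. On these circles $|\phi|\le C$ and $|\zeta|\le\tau/8$. Now apply (5.4) and use $\mu_0(f_\Lambda)=0$. ∎

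## 6. Proof of Theorem 1

Take $\ell=\ell_*$. We first show that
$$\tilde\mu(w_\Lambda)\le C\Lambda(\tau^2+\Lambda^2)(b+\Lambda^2)^{m-1}\qquad(\Lambda\ge1/\ell).\tag{6.1}$$
For $\Lambda\ge\tau$ this follows from (3.7). If $\tau=b^{1/3}$, then $1/\ell>\tau$ and there is nothing more to prove.

Otherwise Lemma 10 applies. Let $\Lambda<\tau$. The density (5.1) is $O(b^{m-1}\tau^2)$, because $\tau^3\ge b$. On $|\lambda|\ge\tau/8$ we have $w_\Lambda\le C(\Lambda/\tau)w_\tau$, and $\tilde\mu(w_\tau)\le Cb^{m-1}\tau^3$. This proves (6.1).

Since $1/\ell=b/(\epsilon\tau^2)\le\tau/\epsilon$, (6.1) gives
$$\tilde\mu(w_{1/\ell})\le Cb^m.\tag{6.2}$$
By Lemma 4(a), the bound on $\mu([-\Lambda,\Lambda])$ follows from (6.1) when $\Lambda\ge1/\ell$, and from (6.2) when $1\le\Lambda\le1/\ell$.

Lemma 4 and (6.2) also give $|\eta(x)-\tilde\eta|\le Cb^m$. To bound $\tilde\eta$, split $\int|\tilde\mu(f_\Lambda)|\,d\Lambda/\Lambda$ into three ranges.

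* The range $\Lambda\ge\sqrt b$ contributes $O(b^m)$ by Lemma 7.
* The range $\tau/12\le\Lambda\le\sqrt b$ contributes $O(b^m(1+b\tau^{-3}+\tau^{-1}))=O(b^m)$ by Lemmas 8 and 9.
* The range $\Lambda\le\tau/12$ contributes $O(b^m)$ by (5.2) if $B_m\ge b^{2/3}$. Otherwise $\tau^3=b$, and by (2.3), (3.5) and (3.7) it contributes at most $C\tilde\mu(w_\tau)\le Cb^m$.

This proves Theorem 1. ∎

## 7. Proof of Theorem 2

Take $F=r\omega$ and $b=(1+\sup|\omega|)r$. By Theorem 1 and Fatou's lemma, it suffices to show that for almost every $x$,
$$\limsup_{r\to\infty}\Big(|r^{-m}\eta(x)-\mathcal E(x)|+r^{-m}\mu_x(\{0\})\Big)\le\frac{q\,|X(x)|}{(2\pi)^mT(x)}.\tag{7.1}$$
The right side is understood to be zero outside $U$.

### 7.1. Points of $U$

The flow of $X$ preserves volume. By Poincaré recurrence, the orbit of almost every $x\in U$ has infinite length in both time directions. So the unit-speed flow $\Phi_t(x)$ of $v$ is defined for all $t\in\mathbb R$. Fix such an $x$. In this subsection constants may depend on $x$.

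For large $r$, $\tau^2=B_m$ is a fixed multiple of $r$, the radius $\ell=\ell_*$ is independent of $r$, and Lemma 10 applies. Differentiating $F(v,\cdot)=0$ gives
$$J_j=B_j\,dv^\flat(e_{2j-1},e_{2j}),\qquad\text{so}\qquad r^m\mathcal E(x)=\frac q{8\pi^2}\sum_jJ_j\prod_{i\ne j}\frac{B_i}{2\pi}.\tag{7.2}$$
This identity holds at every point of $U$.

Put $\Lambda=\kappa\sqrt r$. By (4.1), $r^{-m}I(\Lambda)$ depends only on $\kappa$. By Lemma 8, it is the limit of $r^{-m}\tilde\mu(f_\Lambda)$ for fixed $\kappa$. Lemmas 7–10 bound $r^{-m}|\tilde\mu(f_\Lambda)|$ by $C\min(\kappa,\kappa^{-2})$. Dominated convergence and (4.2) give $r^{-m}\tilde\eta\to\mathcal E(x)$.

Let $\varrho=q|X(x)|/(2\pi)^{m+1}$. By (5.1) and (3.7),
$$r^{-m}\tilde\mu(h)\to\varrho\int h\,d\lambda\qquad\text{for every Borel function }h=O(w).\tag{7.3}$$
Since $g$ is odd, (2.6) now gives
$$\eta(x)\pm\mu(\{0\})=r^m\mathcal E(x)+\mu(g^\pm)+o(r^m),\qquad g^\pm=g_{1/\ell}\pm1_{\{0\}}.\tag{7.4}$$

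By Theorem 1, every sequence $r\to\infty$ has a subsequence along which $r^{-m}\mu$ converges to a positive measure $\nu$, when tested against continuous functions that are $O(w)$. Theorem 1 also gives $\nu([-\Lambda,\Lambda])\le C\Lambda$ for $\Lambda\ge1$. By finite propagation speed and (7.3), $\hat\nu=2\pi\varrho\,\delta_0$ on $(-\ell,\ell)$.

**Lemma 11.** The distribution $\hat\nu$ vanishes on $0<|t|<T(x)$.

*Proof.* Write $D=D_{L_r}$. We first show that for compact $\mathcal K\subset U$,
$$\int_{\mathcal K}\langle(1-\sigma(v^\flat))u,u\rangle\to0\quad\text{as }r\to\infty,\quad\text{uniformly for }\|u\|+\|Du\|\le C.\tag{7.5}$$
Cover $\mathcal K$ by finitely many balls of a small radius $\ell'$ centred in $\mathcal K$. Choose functions $\phi_i$ supported in these balls, with $\sum\phi_i^2\le1$ and equality on $\mathcal K$. Apply Lemma 5, with radius $\ell'$, to each $\phi_iu$. At the centres $B_m\ge cr$, and on each ball $\sigma_n=\sigma(v^\flat)+O(\ell')$. Summing, the integral in (7.5) is at most $C\ell'+C_{\ell'}r^{-1/2}$. This proves (7.5).

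Let $\mathcal J$ be a compact subinterval of $\{0<|t|<T(x)\}$. For all small $\delta$, the flow is defined on the closed ball $\mathcal B$ of radius $2\delta$ about $x$ for $|t|\le\max_{\mathcal J}|t|$, and $\Phi_t(\mathcal B)\cap\mathcal B=\emptyset$ for $t\in\mathcal J$.

Choose $\phi$ with $\hat\phi\in C_c^\infty(-1,1)$ and $\phi(0)=1$. For a unit vector $e$ in the fibre at $x$, put
$$u_e(t)=r^{-m/2}e^{-itD}\phi(\delta D)\,\delta_xe .$$
Then $u_e(0)$ is supported in the ball of radius $\delta$. By Theorem 1, $\|u_e(t)\|+\|Du_e(t)\|\le C_\delta$.

Take a smooth function $0\le\varphi_0\le1$ supported in $\mathcal B$ and equal to $1$ on the ball of radius $\delta$. Let $\varphi_t=\varphi_0\circ\Phi_{-t}$, extended by zero. Then
$$\frac d{dt}\langle\varphi_tu_e,u_e\rangle=\big\langle(\sigma(d\varphi_t)-d\varphi_t(v))u_e,u_e\big\rangle .$$
For any covector $\xi$, the compression of $\sigma(\xi)-\xi(v)$ to the $+1$ eigenspace of $\sigma(v^\flat)$ is zero. By (7.5), the right side therefore tends to zero uniformly on our time interval. Hence $\langle(1-\varphi_t)u_e(t),u_e(t)\rangle\to0$.

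For $t\in\mathcal J$, the function $\varphi_t$ vanishes on the support of $u_e(0)$. So $\langle u_e(t),u_e(0)\rangle\to0$. Summing over an orthonormal basis of vectors $e$ gives
$$\int e^{-it\lambda}|\phi(\delta\lambda)|^2\,d\nu(\lambda)=0\qquad(t\in\mathcal J).$$
Now let $\delta\to0$, in the sense of distributions. ∎

We use Beurling's function [V]. This is a real entire function $\mathsf B$ of exponential type $2\pi$ such that, on $\mathbb R$,
$$\mathsf B\ge\operatorname{sign},\qquad\mathsf B(0)=1,\qquad\mathsf B-\operatorname{sign}=O(\langle\lambda\rangle^{-2}),\qquad\int(\mathsf B-\operatorname{sign})=1 .$$
For $0<T'<T(x)$ put
$$h(\lambda)=\mathsf B(T'\lambda/2\pi)-(\operatorname{sign}*\rho)(\ell\lambda).$$
Then $h\ge g^+$, $h=O(\langle\lambda\rangle^{-2})$ and $\int h=2\pi/T'$. The support of $\hat h$ is a compact subset of $\{|t|<\max(\ell,T(x))\}$, where $\hat\nu=2\pi\varrho\,\delta_0$. Mollifying $\hat h$ and using the linear growth of $\nu$, we get $\nu(h)=2\pi\varrho/T'$.

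The function $g^+$ is upper semicontinuous and $O(w)$. So along our subsequence,
$$\limsup r^{-m}\mu(g^+)\le\nu(g^+)\le\nu(h)=2\pi\varrho/T'.$$
Since $-g^-(\lambda)=g^+(-\lambda)$, the same bound holds for $-g^-$. Let $T'\to T(x)$ and use (7.4). This proves (7.1) at $x$.

### 7.2. Points outside $U$

At almost every zero of a smooth function, its derivative also vanishes. So we may assume that $\omega^m$ and $\nabla(\omega^m)$ both vanish at $x$. Then $B_m=0$, $\tau=b^{1/3}$ and $I=0$. Fix $K\ge1$ and take $\ell=K/\tau$, which is admissible for large $r$.

**Claim.** Uniformly for $\tau/K\le\Lambda\le K\tau$,
$$(\tilde\mu-\mu_0)(f_\Lambda)=o(b^m),\qquad(\tilde\mu-\mu_0)(w_\Lambda)=o(b^m).\tag{7.6}$$

*Proof of the claim.* If $\omega(x)$ has rank less than $2m-2$, then $N(\Lambda)=O(b^{m-1/3})$, and (3.2) suffices.

Assume that the rank is $2m-2$. Since $\omega^{m-1}\wedge\nabla_k\omega=0$ at $x$, we have $(\nabla_kF)_{ac}(x)=0$ whenever both $a$ and $c$ exceed $2m-2$. By (2.4) and (3.4),
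$$V=\sum_{a\le2m-2}(M_ay_a+u_a\sigma_a)+\mathcal O_1(1),$$
with matrix functions $M_a\in\mathcal O_0(\Lambda^2)$ and scalar functions $u_a\in\mathcal O_0(\Lambda)$. For $m=1$ the sum is empty.

For $j<m$, the number $B_j$ is a fixed positive multiple of $b$. So the operators
$$G_{2j-1}=-\Pi_{2j}/B_j,\qquad G_{2j}=\Pi_{2j-1}/B_j$$
lie in $\mathcal O_1(b^{-1/2})$. The guiding-centre coordinates $y_a-G_a$ commute with $D_0$. Put $\varepsilon=\Lambda b^{-1/2}=O(b^{-1/6})$.

By the resolvent identity, each difference in (7.6) is a linear combination of terms
$$\operatorname{tr}\big[\mathsf A\,\Lambda RVR_0\,\mathsf A_0\big](0,0).$$
Here $R$ and $R_0$ are the resolvents of $\tilde D$ and $D_0$ at the same point $\pm i\Lambda$. The operators $\mathsf A$ and $\mathsf A_0$ are products of normalized resolvents of $\tilde D$ and $D_0$ respectively, with at least $2p-3=2m+3$ factors in total. We treat the three parts of $V$ using (3.2).

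* The remainder $\mathcal O_1(1)$ contributes $O(N(\Lambda)/\Lambda)$.
* Since $y_a\delta_0=0$, we have $y_aR_0\mathsf A_0\delta_0=[y_a,R_0\mathsf A_0]\delta_0=[G_a,R_0\mathsf A_0]\delta_0$. So $M_ay_a$ contributes $O(\varepsilon N(\Lambda))$.
* Since $\sigma_a=i[D_0,G_a]$, we have $u_a\sigma_a=i[D_0,u_aG_a]+\mathcal O_1(\varepsilon\Lambda)$. Moreover,
$$R[D_0,u_aG_a]R_0=(1-RV)u_aG_aR_0-Ru_aG_a\in\mathcal O_0(\varepsilon/\Lambda).$$
So $u_a\sigma_a$ also contributes $O(\varepsilon N(\Lambda))$.

As $N(\Lambda)=O(b^m)$, the claim follows. ∎

By Lemma 4 and (2.3), with $C$ independent of $K$,
$$|\eta(x)|+\mu(\{0\})\le C\tilde\mu(w_{\tau/K})+C\int_{\tau/K}^\infty|\tilde\mu(f_\Lambda)|\frac{d\Lambda}\Lambda .$$
By (7.6) and (3.1), the first term is at most $(CK^{-3}+o(1))b^m$. Split the integral into four ranges.

* On $[\tau/K,K\tau]$ it is $o(b^m)$, by (7.6).
* On $[K\tau,\sqrt b]$ it is at most $(CK^{-3}+o(1))b^m$, by Lemma 8 with parameter $1$.
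* On $[\sqrt b,K\sqrt b]$ it is $o(b^m)$, by Lemma 8.
* On $[K\sqrt b,\infty)$ it is at most $CK^{-2}b^m$, by Lemma 7.

Let $r\to\infty$ and then $K\to\infty$. This proves (7.1) at $x$ and completes the proof of Theorem 2. ∎

## 8. Spectral flow and sharpness

*Proof of Corollary 3.* By the Atiyah–Patodi–Singer theorem on $[0,r]\times Y$, the spectral flow minus $\frac12(\eta(D_r)+\dim\ker D_r)$ is a polynomial in $r$ of degree at most $m+1$. Its term of degree $m+1$ is the one displayed in (a). So (a) follows from Theorem 1.

For (b), the formula is [Ts, (1.2)]:
$$\mathsf f_a(A_0,r)=\frac{r^2}{32\pi^2}\int_Ya\wedge da+\frac r{16\pi^2}\int_Ya\wedge iF_{A_0}+\tfrac12(\eta+\dim\ker)(D_{A_0-ira})+\text{const}.$$
Tsai's Clifford multiplication is $i\sigma$, and $A_0-ira$ is a connection on the determinant bundle. So his operator is $-D_{L_r}$, with $\omega=da/2$ and $q=1$. In dimension three,
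$$|X|=|\omega|,\qquad\mathcal E\,\mathrm{vol}=\frac1{8\pi^2}\,\frac{{*\omega}\wedge d{*\omega}}{|\omega|}.$$
Now apply Theorem 2. ∎

**Sharpness of Theorem 2.** Let $Y$ be the product of a flat torus $\mathbb T^{2m}$ and a circle of length $T$, with the trivial spin structure. Let $L_r$ be the $r$-th power of a line bundle on $\mathbb T^{2m}$ with constant positive curvature $\omega$. The spinors in the lowest Landau level that are constant along the circle are harmonic. They span a space of dimension
$$r^m(2\pi)^{-m}\int_{\mathbb T^{2m}}\frac{\omega^m}{m!}=r^m(2\pi)^{-m}\int_Y\frac{|X|}T.$$
So equality holds in Theorem 2. The exponent $m$ is also attained by the eta invariant of the family $D_r$; see [S1, S2].

**Sharpness of Corollary 3(b).** Take the unit sphere $S^3$ with its standard contact form, so that $da=2{*a}$, and with the canonical spin$^c$ connection. Then $T=2\pi$, and the bound in (b) equals $1/4$. The holomorphic homogeneous polynomials of degree $k$ on $\mathbb C^2$ give $k+1$ eigensections with eigenvalue $r/2-k$. For large $r$ all zero crossings are positive [Ts, §2.3]. So $\mathsf f_a$ jumps by at least $r/2$ at $r=2k$, and therefore $\limsup|R(r)|/r=1/4$.

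## References

[APS] M. F. Atiyah, V. K. Patodi, I. M. Singer, *Spectral asymmetry and Riemannian geometry I, III*, Math. Proc. Cambridge Philos. Soc. 77 (1975), 43–69; 79 (1976), 71–99.

[BF] J.-M. Bismut, D. S. Freed, *The analysis of elliptic families II*, Comm. Math. Phys. 107 (1986), 103–163, §2.

[CT] J.-M. Combes, L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973), 251–270.

[DS] M. Dimassi, J. Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit*, Cambridge University Press, 1999.

[ES] L. Erdős, J. P. Solovej, *Uniform Lieb–Thirring inequality for the three dimensional Pauli operator with a strong non-homogeneous magnetic field*, arXiv:math-ph/0304017.

[S1] N. Savale, *Asymptotics of the eta invariant*, arXiv:1403.7020.

[S2] N. Savale, *Koszul complexes, Birkhoff normal form and the magnetic Dirac operator*, arXiv:1511.08545.

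[S3] N. Savale, *A Gutzwiller type trace formula for the magnetic Dirac operator*, arXiv:1806.10956.

[S4] N. Savale, *Hyperbolicity, irrationality exponents and the eta invariant*, arXiv:2009.07549.

[Ta1] C. H. Taubes, *The Seiberg–Witten equations and the Weinstein conjecture*, Geom. Topol. 11 (2007), 2117–2202.

[Ta2] C. H. Taubes, *Asymptotic spectral flow for Dirac operators*, arXiv:math/0612126.

[Ts] C.-J. Tsai, *Dirac spectral flow on contact three manifolds I: eigensection estimates and spectral asymmetry*, arXiv:1307.4604.

[V] J. D. Vaaler, *Some extremal functions in Fourier analysis*, Bull. Amer. Math. Soc. 12 (1985), 183–216.
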